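\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{thr}{Theorem}
\newtheorem{lm}{Lemma}[section]
\newtheorem{prp}[lm]{Proposition}
\newcommand{\po}{{\partial\Omega}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\title[The degenerate Monge-Amp\`ere equation]{The degenerate Monge-Amp\`ere equation on almost complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Dirichlet problem for the Monge-Amp\`ere equation with density $f\geq0$ on almost complex manifolds in the class $\cC^{1,1}(\bar\Omega)$, assuming that $f^{1/n}\in\cC^{1,\alpha}$ for some $\alpha>1-2/n$. This threshold cannot be lowered. The domain may be strictly pseudoconvex, or arbitrary if there is a subsolution.
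\end{abstract}

\maketitle

Let $(M,J)$ be an almost complex manifold with $\dim_{\mathbb R}M=2n\geq4$ and with a smooth volume form $dV$. Pli\'s \cite{p1} proved that in a smooth strictly pseudoconvex domain the equation $(\ddb u)^n=dV$ has exactly one smooth plurisubharmonic solution with given smooth boundary values. Here we allow the right hand side to vanish and to have fewer than two derivatives, and we do not require pseudoconvexity.

Let $\Omega\Subset M$ be a domain with nonempty boundary of class $\cC^{3,1}$. Given a real $(1,1)$ form $\chi\in\cC^{1,1}(\bar\Omega)$ and functions $f\geq0$ and $\varphi\in\cC^{3,1}(\bar\Omega)$, consider the problem
\begin{equation}\label{DP}
\left\{\begin{array}{ll}
\chi+\ddb u\geq0&\mbox{in }\Omega,\\
(\chi+\ddb u)^n=f\,dV&\mbox{in }\Omega,\\
u=\varphi&\mbox{on }\po.
\end{array}\right.
\end{equation}
For $u\in\cC^{1,1}$ the first two lines are understood almost everywhere. A \emph{subsolution} is a function $\underline u\in\cC^{3,1}(\bar\Omega)$, equal to $\varphi$ on $\po$, with $\chi+\ddb\underline u>0$ and $(\chi+\ddb\underline u)^n\geq f\,dV$ on $\bar\Omega$. If $\Omega$ is strictly pseudoconvex, that is, if it has a $\cC^{3,1}$ defining function $\rho$ with $\ddb\rho>0$ on $\bar\Omega$, then $\varphi+C\rho$ is a subsolution for large $C$. Our main result is:

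\begin{thr}\label{main}
Let $f^{1/n}\in\cC^{1,\alpha}(\bar\Omega)$, where $1-\frac2n<\alpha\leq1$. Assume that $\Omega$ is strictly pseudoconvex or, more generally, that there is a subsolution. Then \eqref{DP} has a unique solution $u\in\cC^{1,1}(\bar\Omega)$. If the data and the subsolution are smooth and $f>0$ on $\bar\Omega$, then $u\in\cC^\infty(\bar\Omega)$.
\end{thr}

In the next statement $\cC^\gamma$ means $\cC^{0,\gamma}$ for $\gamma\leq1$ and $\cC^{1,\gamma-1}$ for $\gamma>1$. Theorem \ref{main} thus covers $f^{1/n}\in\cC^\gamma$ with $\gamma>2-\frac2n$.

\begin{thr}\label{crit}
i) For every $0<\gamma<2-\frac2n$ there are data in the unit ball of $\mathbb C^n$, with $\chi=0$, smooth $\varphi$ and $f^{1/n}\in\cC^\gamma$, for which \eqref{DP} has no $\cC^{1,1}$ solution.

ii) If $f^{1/n}\in\cC^{2-2/n}(\bar\Omega)$ and there is a subsolution, then \eqref{DP} has a viscosity solution which belongs to $\cC^{1,\beta}(\bar\Omega)$ for all $\beta<1$.
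\end{thr}

We do not know whether one can take $\beta=1$ in ii).

In $\mathbb C^n$ the smooth nondegenerate problem was solved in \cite{ckns}, and under the subsolution condition in \cite{g}. For the almost complex version of the latter see \cite{z}, and for positive H\"older densities in $\mathbb C^n$ see \cite{hz}. In the degenerate case Krylov \cite{k} obtained $\cC^{1,1}(\bar\Omega)$ solutions in strictly pseudoconvex domains of $\mathbb C^n$ when $f^{1/n}\in\cC^{1,1}$. Theorem \ref{main} removes integrability and pseudoconvexity from his theorem and lowers the exponent from $2$ to any number above $2-\frac2n$. It applies, for instance, to $f=g^p$ with $p>n-1$, where $g\geq0$ is $\cC^{1,1}$ near $\bar\Omega$. For the real equation $p=n-1$ is allowed \cite{gtw}.

On closed almost Hermitian manifolds the Hessian was estimated by Chu, Tosatti and Weinkove \cite{ctw}, and by Chu \cite{c} when $f^{1/n}$ is only nonnegative, Lipschitz and semiconvex. Chu's application to the Dirichlet problem concerns K\"ahler manifolds with weakly pseudoconcave boundary. For nonintegrable $J$ and $f=0$ the solution in a strictly pseudoconvex domain was known to be continuous \cite{hl} and Lipschitz \cite{p1}. We return to this case in the last section.

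We estimate second differences by a maximum principle for functions of three points. Such arguments go back to Ishii and Lions \cite{il}. Hung, Liu and Trudinger \cite{hlt} used a three-point function with a concave modulus for interior estimates with rough right hand side. The sequel \cite{hlt2} treats interior estimates in $\mathbb C^n$ by combining a strict inequality along the segment with a determinant inequality, and we use the same mechanism. At the boundary we follow Krylov's scheme as presented in \cite{itw}: first a weak interior estimate, then an upper bound for second differences of the normal derivative, and finally a barrier. What we add is a version of the three-point argument which needs no holomorphic maps, and test functions with which it works up to a boundary with arbitrary Levi form.

\numberwithin{equation}{section}
\section{notation}

Let $\zeta_1,\dots,\zeta_n$ be a local frame of $T^{1,0}M$. For a function $\phi$ let $\partial\phi$ be the column $(\zeta_j\phi)$ and let
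$$A\phi=\big(\zeta_j\bar\zeta_k\phi-[\zeta_j,\bar\zeta_k]^{0,1}\phi\big)_{j,k}$$
be the matrix of $\ddb\phi$. We identify real $(1,1)$ forms with hermitian matrices, and vectors of $T^{1,0}M$ with rows. For real functions $\phi_l$ we have the chain rule
\begin{equation}\label{chain}
A\big(\Phi(\phi_1,\dots,\phi_m)\big)=\sum\Phi_l\,A\phi_l+\sum\Phi_{kl}\,\partial\phi_k(\partial\phi_l)^*.
\end{equation}

Write $\Omega=\{\psi>0\}$, where $\psi\in\cC^{3,1}$ and $d\psi\neq0$ on $\po$, and put $\omega=\chi+\ddb\underline u$. We may assume that $\omega^n>f\,dV$ on $\bar\Omega$. Indeed, the solution of $\tr(\omega^{-1}A\phi)=1$, $\phi|_\po=0$, is of class $\cC^3$. Approximating $\phi/\psi$ in $\cC^2$ by smooth functions, we get $\tilde\phi\in\cC^{3,1}$ which vanishes on $\po$ and has $\tr(\omega^{-1}A\tilde\phi)>0$. It suffices to add a small positive multiple of $\tilde\phi$ to $\underline u$.

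For $R\geq0$ put $D(R)=(\det R/\det\omega)^{1/n}$. In terms of $w=u-\underline u$, problem \eqref{DP} reads
\begin{equation}\label{NP}
U:=\omega+Aw\geq0,\qquad D(U)=h,\qquad w|_\po=0.
\end{equation}
Here $h$ has the regularity of $f^{1/n}$, and $0\leq h\leq1-\epsilon_0$ for some $\epsilon_0>0$. The function $D$ is increasing and concave. Simultaneous diagonalization gives
\begin{equation}\label{det}
D(R+R')^n\geq D(R')^n\Big(1+\frac{eRe^*}{eR'e^*}\Big)\qquad(R\geq0,\ R'>0,\ e\neq0).
\end{equation}

We fix a smooth $J$-invariant Riemannian metric and, by Nash's theorem, an isometric embedding of a neighborhood of $\bar\Omega$ into some $\mathbb R^N$. Points and tangent vectors are regarded as elements of $\mathbb R^N$. The scalar product $\langle\cdot,\cdot\rangle$ is extended $\mathbb C$-bilinearly.

\section{comparison principle}

\begin{prp}\label{cp}
Let $w_1,w_2\in\cC^{1,1}(\bar\Omega)$ and $\omega+Aw_j\geq0$. If $w_1\leq w_2$ on $\po$ and $D(\omega+Aw_1)\geq D(\omega+Aw_2)+c$ a.e. for some $c>0$, then $w_1\leq w_2$ in $\Omega$.
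\end{prp}

\begin{proof}
Otherwise $w_1-w_2$ has an interior maximum. By Jensen's lemma \cite[Lemma A.3]{cil}, outside any given null set there are points tending to the maximum point at which $A(w_1-w_2)\leq o(1)\omega$. As $Aw_1$ and $Aw_2$ are bounded, this contradicts the hypothesis.
\end{proof}

\begin{prp}\label{stab}
If $w_1,w_2\in\cC^{1,1}(\bar\Omega)$ solve \eqref{NP} with right hand sides $h_1,h_2\leq1-\epsilon_0$, then
$$\|w_1-w_2\|_\infty\leq\epsilon_0^{-1}\|h_1-h_2\|_\infty\max_j\|w_j\|_\infty.$$
\end{prp}

\begin{proof}
Let $\epsilon_0^{-1}\|h_1-h_2\|_\infty<t<1$. By concavity,
$$D(\omega+(1-t)Aw_1)\geq(1-t)h_1+t\geq h_1+t\epsilon_0.$$
Hence $(1-t)w_1\leq w_2$. Now exchange $w_1$ and $w_2$.
\end{proof}

\section{a priori estimate}

\subsection{technical preparation}

Until Subsection \ref{ex} we assume that $\psi,\omega,h$ are smooth in a fixed neighborhood of $\bar\Omega$, that $0<h\leq1-\epsilon_0$ on $\bar\Omega$, and that $w\in\cC^\infty(\bar\Omega)$ solves \eqref{NP}. Put
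$$H=1+\|h\|_{\cC^{1,\alpha}},\qquad\theta=\frac{2-n(1-\alpha)}{12}\in\Big(0,\frac16\Big].$$
Positive constants $C,c$, and those implied by $O(\cdot)$, are \emph{under control}. They depend only on the embedded almost complex manifold, on $\alpha$ and $\epsilon_0$, on upper bounds for $\|\psi\|_{\cC^4}$, $\|\omega\|_{\cC^2}$, $\|h\|_{\cC^1}$, and on positive lower bounds for $\omega$ and $|\psi|+|\nabla\psi|$. They depend neither on $H$ nor on $\inf h$. Dependence on a further parameter is shown by a subscript.

\begin{prp}\label{apriori}
We have $\|w\|_{\cC^2(\bar\Omega)}\leq CH^2$.
\end{prp}

Put $F=\frac hnU^{-1}$, $L\phi=\tr(FA\phi)$, $\cF=\tr(F\omega)$ and $|\beta|_F^2=\beta^*F\beta$. The arithmetic-geometric mean inequality gives
\begin{equation}\label{L}
\tr(FR)\geq D(R)\ \mbox{ for }R\geq0,\qquad\cF\geq1,\qquad Lw=h-\cF\leq-\epsilon_0\cF.
\end{equation}

Let $Y$ be a real vector field with $\cC^2$ norm under control. Then
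$$A(Yw)_{jk}=Y(Aw)_{jk}+\zeta_j[\bar\zeta_k,Y]w+\bar\zeta_k[\zeta_j,Y]w+O(|\nabla w|).$$
Differentiating the equation we get $\tr(F\,Y(Aw))=O(\cF)$. Suppose that $[\zeta_j,Y]=\sum a_{jk}\zeta_k+\sum b_{jl}X_l$, where the $X_l$ are real fields and all terms have $\cC^1$ norms under control. Since $UF=\frac hnI$, the first sum contributes $O((1+|\nabla w|)\cF)$ to $L(Yw)$. Therefore
\begin{equation}\label{comm}
|L(Yw)|\leq C(1+|\nabla w|)\cF+C\sqrt\cF\sum|b_{jl}|\,|\partial(X_lw)|_F.
\end{equation}

In a collar $\{|\psi|\leq c\}$ put $\nu=\nabla\psi/|\nabla\psi|^2$, so that $\nu\psi=1$ and $(J\nu)\psi=0$. There we can use \emph{adapted frames}, in which $\partial\psi$ is the constant column $(0,\dots,0,1)^T$. We also have \emph{boundary coordinates} $(x',d)$, in which $d=\psi$ and $\partial/\partial d=\nu$. These frames and coordinates have $\cC^3$ norms under control.

\subsection{uniform estimate}

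\begin{lm}\label{unif}
We have $c\psi\leq w\leq C\psi$.
\end{lm}

\begin{proof}
For small $c$ we have $D(\omega+cA\psi)\geq1-\epsilon_0/2$, so Proposition \ref{cp} gives the lower bound. Since $\tr(\omega^{-1}Aw)\geq-n$, the function $w$ lies below the solution of the linear problem $\tr(\omega^{-1}A\phi)=-n$, $\phi|_\po=0$. This solution is at most $C\psi$.
\end{proof}

After multiplying $\psi$ by a constant we have $\psi\leq w\leq C\psi$. Fix $C_0\geq\sup w$. For a large $\lambda$ we will use the function
$$V_0(t)=-e^{\lambda(C_0-t)},\qquad V_0'\geq\lambda,\quad V_0''=-\lambda V_0'\quad\mbox{on }[0,C_0].$$

\subsection{gradient estimate}

The first lemma uses B{\l}ocki's method \cite{b}; compare \cite{c}.

\begin{lm}\label{grad}
We have $|\nabla w|\leq C$.
\end{lm}

\begin{proof}
By Lemma \ref{unif} we may assume that $\log|\nabla w|-V_0(w)$ has its maximum at $z\in\Omega$, and that $\Lambda=|\nabla w(z)|\geq1$. Choose a real field $X$ with $X(z)=\nabla w/\Lambda$ and $\mathcal L_XJ=0$ at $z$. In coordinates one can take the affine field with derivative $\frac12J\,\partial_XJ(z)$. Then $[\zeta_j,X](z)\in T^{1,0}M$, so \eqref{comm} gives $|L(Xw)|\leq C\Lambda\cF$ at $z$.

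Put $Z=X-iJX$, $\phi=Zw/\Lambda$ and $\beta=\partial\bar\phi$. Then $\phi(z)=1$, and $\log|\phi|-\log|X|-V_0(w)$ has a local maximum at $z$. At this point
$$\partial\phi=-\beta+2V_0'\partial w+O(1),\qquad\beta=UZ^*/\Lambda+O(1).$$
The second formula gives $\beta^*F\partial w=\frac hn+O(\sqrt\cF|\partial w|_F)$. Hence
$$L\log|\phi|=\re(L\phi-\beta^*F\partial\phi)\geq-C\cF-CV_0'(1+\sqrt\cF|\partial w|_F),$$
and the maximum principle yields
$$0\geq V_0'\big(\cF+\lambda|\partial w|_F^2-C-C\sqrt\cF|\partial w|_F\big)-C\cF.$$
For large $\lambda$ we obtain $\cF+|\partial w|_F^2\leq C$. By \eqref{L}, $D(\omega+\partial w(\partial w)^*)\leq C$, so $\Lambda\leq C$.
\end{proof}

In the collar, let $X_1,\dots,X_N$ be the projections of the coordinate vectors of $\mathbb R^N$ to the tangent spaces of the level sets of $\psi$. As in \cite{ckns,p1} we use the function $S=\sum(X_lw)^2$.

\begin{lm}\label{tang}
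In the collar we have $L(\nu w+S)\geq-C\cF$ and $|X_lw|\leq C\psi$.
\end{lm}

\begin{proof}
The fields $\zeta_k$ and $X_l$ span $T_{\mathbb C}M$, so \eqref{comm} applies to $Y=\nu$ and $Y=\pm X_l$. As $LS=2\sum|\partial(X_lw)|_F^2+2\sum X_lw\,L(X_lw)$, we get $L(Yw+S)\geq-C\cF$. For large $C$ the function $\pm X_lw+S-Cw$ is therefore $L$-subharmonic in $\{0<\psi<c\}$. It is nonpositive on the boundary of this set, hence also inside.
\end{proof}

Put
$$v=w/\psi\in\cC^\infty(\bar\Omega),\qquad K=1+\sup|\nabla v|.$$
We have shown that $|v|+|\nabla_{x'}v|\leq C$ in boundary coordinates. For unit vectors $X$ and points $x,y\in\bar\Omega$ it follows that
\begin{equation}\label{lip}
\begin{gathered}
|Xw|\leq C(|X\psi|+\psi),\\
|v(x)-v(y)|\leq C|x-y|+CK|\psi(x)-\psi(y)|.
\end{gathered}
\end{equation}
The main task is to bound $K$.

\subsection{functions of three points}

A \emph{configuration} consists of points $x_-,x_0,x_+\in\bar\Omega$ and real nodes $t_-<t_0<t_+$. Put
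$$a=t_+-t_0,\quad b=t_0-t_-,\quad r=a+b,\quad s=\min(a,b).$$
We take $t_0=0$ unless the nodes are being varied. For a function $\phi(x,t)$, with $\phi_j=\phi(x_j,t_j)$, we use the divided differences
$$\delta\phi=\frac{\phi_+-\phi_-}r,\qquad\delta^2\phi=\frac{\phi_+}{ar}-\frac{\phi_0}{ab}+\frac{\phi_-}{br}.$$
In particular we put
$$\xi=\delta x\in\mathbb R^N,\quad\eta=\delta^2x\in\mathbb R^N,\quad p=\delta\psi,\quad q=\delta^2\psi.$$
Note that $x_+-x_0=a(\xi+b\eta)$ and $x_0-x_-=b(\xi-a\eta)$, and similarly for $\psi$.

Suppose that $|\xi|\leq2$ and $r(1+|\eta|)$ is small. Projecting the interpolating parabola from $\mathbb R^N$ to $M$, we get a curve $x(t)$ with $x(t_j)=x_j$. It may leave $\bar\Omega$, so we extend $w$ and $v$ smoothly. No constant under control will depend on these extensions. Divided differences along $x(t)$ depend smoothly on $(x_0,\xi,\eta,a,b)$, even when nodes coincide. So a sequence of such configurations with bounded $\eta$ has a subsequence converging to a \emph{limit configuration}, in which $ab=0$ is allowed.

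\begin{lm}\label{limit}
Consider a limit configuration and put $\bar p=|p|+r|q|$.

i) If one of its points lies on $\po$, then $\psi(x_j)\leq r\bar p$ for all $j$, and for some $k$
$$\delta^2w\leq C\bar p(1+K\bar p)+q\,v(x_k).$$

ii) Suppose that its points lie in $\Omega$ and $ab=0$. Let $T=T_0+(ab)^\theta T_1$, where $T_1>0$ and $T_0,T_1$ are Lipschitz functions of the nodes along $x(t)$. Then $T$ takes larger values at some arbitrarily close configurations.
\end{lm}

\begin{proof}
i) If $\psi(x_i)=0$, the Leibniz rule for $w=\psi v$ gives
$$\delta^2w=\frac{\psi_i-\psi_j}{t_i-t_j}\cdot\frac{v_j-v_k}{t_j-t_k}+q\,v_k,$$
where $i,j,k$ are distinct. All first divided differences of $\psi$ are bounded by $\bar p$. By \eqref{lip} those of $v$ are bounded by $C(1+K\bar p)$, and this bound passes to limit configurations.

ii) Replacing $a,b$ by $a+t,b+t$ on the same curve increases $(ab)^\theta$ by at least $t^{2\theta}$, and $2\theta<1$.
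\end{proof}

Call a configuration \emph{regular} if its points lie in $\Omega$, $\frac12\leq|\xi|\leq2$, $|\eta|\leq C$ and $r$ is small. Then the derivatives of $x(t)$ are under control. We vary a regular configuration in two ways.

\smallskip
\emph{Moving the points.} Fix a frame near $x_0$. A \emph{lift} is a smooth $n\times n$ complex matrix function $G(t)$ with $G(0)=I$. Given a lift, there are maps $\Phi_\pm$ defined near $x_0$, with $\Phi_\pm(x_0)=x_\pm$, such that for every $\phi$
$$\partial(\phi\circ\Phi_\pm)(x_0)=G_\pm\partial\phi(x_\pm),\qquad A(\phi\circ\Phi_\pm)(x_0)=G_\pm A\phi(x_\pm)G_\pm^*.$$
Indeed, at one point we can freely prescribe the value, the column $\partial$ and the hermitian matrix $A$ of a real function. So we can arrange these identities for $2n$ coordinate functions $\phi$, and \eqref{chain} gives them in general. Integrability plays no role here.

For a function $T$ of the configuration, let $\partial[T]$, $\zeta[T]$, $A[T]$, $L[T]$ denote the corresponding derivatives at $x_0$ of $z\mapsto T(\Phi_-(z),z,\Phi_+(z))$, with the nodes fixed. Thus
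\begin{equation}\label{lift}
\partial[\delta^k\phi]=\delta^k(G\,\partial\phi),\qquad A[\delta^k\phi]=\delta^k(G\,A\phi\,G^*)\qquad(k=1,2).
\end{equation}
For $\xi,\eta,p,q$ these quantities are bounded in terms of $\|G\|_{\cC^2}$.

Let $e(t)$ be the row of $\frac12(\dot x-iJ\dot x)(t)$, and let $e=e(0)$. The \emph{tangent lift} is
$$G(t)=I+e^*(e(t)-e)/ee^*.$$
It satisfies $eG(t)=e(t)$, and its $\cC^2$ norm is under control.

\smallskip
\emph{Moving the nodes.} Keep the curve fixed and put $x_j=x(t_j)$. Then $T$ becomes a function of the nodes. With $\partial_j=\partial/\partial t_j$ we define
$$\cE T=\sum_{i<j}\Big(\frac{\partial_iT-\partial_jT}{t_i-t_j}-\partial_i\partial_jT\Big).$$

\begin{lm}\label{three}
At a regular configuration the following hold.

i) Let $\|G\|_{\cC^2}+|k|\leq m$, where $k\in\mathbb R$, and let $r$ be small in terms of $m$. Then
$$L[\delta^2w]+kL[\delta w]\geq-C_m(\cF+Hs^{\alpha-1}).$$

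ii) If $T$ has a local maximum there, then $R=-A[T]\geq0$ for every lift. For the tangent lift, $eRe^*\geq\frac12\cE T$.

iii) We have $\cE\delta^2\phi=0$ for every $\phi$. If $|\partial_iY|\leq Y_1$, and $|\partial_i\partial_jY|\leq Y_2$ for $i\neq j$, then $|\cE Y|\leq C(Y_1/s+Y_2)$. If moreover $Y\geq0$, then
$$\cE\big((ab)^\theta Y\big)\geq\tfrac34\theta s^{2\theta-2}Y-C(Y_1/s+Y_2).$$
\end{lm}

\begin{proof}
i) By \eqref{lift}, the left hand side equals
$$(\delta^2+k\delta)\tr\big(F(x_0)GUG^*\big)+O_m(\cF).$$
By \eqref{L}, at each node the trace is at least
$$g(t)=|\det G(t)|^{2/n}\,h(x(t))\Big(\frac{\det\omega(x(t))}{\det\omega(x_0)}\Big)^{1/n},$$
with equality at $t_0$. The coefficients of $\delta^2+k\delta$ at $t_\pm$ are positive, so we may replace the trace by $g$. Finally, $|\delta g|\leq C_m$ and $|\delta^2g|\leq C_mHr^{\alpha-1}\leq C_mHs^{\alpha-1}$.

ii) The first claim is clear. Let $T''\leq0$ be the Hessian of $T$ with respect to the three points, and let $\mathbf v=(\dot x(t_j))_j$. Since $dT=0$ and $eG_j=e(t_j)$,
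$$4eA[T]e^*=T''(\mathbf v,\mathbf v)+T''(J\mathbf v,J\mathbf v)\leq T''(\mathbf v,\mathbf v)=\Big(\sum\partial_j\Big)^2T.$$
As $\partial_jT=0$ and $\partial_j^2T\leq0$, the last expression is at most $-2\cE T$.

iii) The $(i,j)$ term of $\cE T$ equals $-(t_i-t_j)^{-1}\partial_i\partial_j((t_i-t_j)T)$. It vanishes for $T=\delta^2\phi$, because $(t_i-t_j)\delta^2\phi$ is the difference of a function independent of $t_j$ and a function independent of $t_i$. Direct differentiation gives
$$\cE(ab)^\theta=\theta(1+\theta)(ab)^\theta\big(a^{-2}-(ab)^{-1}+b^{-2}\big)\geq\tfrac34\theta s^{2\theta-2}.$$
The rest follows from the product rule.
\end{proof}

\subsection{$\cC^{1,1}$ estimate}

We begin with a bound for the Hessian in which $K$ has an arbitrarily small coefficient, except in the normal direction.

\begin{lm}\label{weak}
For every small $\kappa>0$ and every configuration with $\frac12\leq|\xi|\leq2$,
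$$\delta^2w\leq CK(\kappa+p^2)+C_\kappa H+4|\eta|^2.$$
In particular, for unit vectors $X$,
\begin{equation}\label{hess}
\nabla^2w(X,X)\leq CK\big(\kappa+(X\psi)^2\big)+C_\kappa H.
\end{equation}
\end{lm}

\begin{proof}
\emph{Step 1: the test function.} We will choose a large $\lambda$ and then a small $\gamma$, both under control. After that $\kappa$ is any sufficiently small number, and $\varepsilon\leq\kappa/2$ is chosen last, depending on $\kappa$. Put
$$V=V_0+V_1,\quad V_1(t)=\log\frac{\kappa(t+\varepsilon)}{t+\kappa},\quad m(t)=\frac1{1+\gamma\log(1+t/\varepsilon)},$$
$$\mu=2m(\psi)-m(w),\qquad B=e^{V(w)}|\xi|^2+\mu p^2,$$
where $w$ and $\psi$ are evaluated at $x_0$. Since $m(\psi)\leq\mu\leq2m(\psi)$, we have
$$c_\kappa|\xi|^2\leq B\leq\kappa|\xi|^2+2p^2.$$
In particular $abB\leq C|x_+-x_-|^2\leq C$. So for a small $c_1$ under control, $\tilde B=B-c_1(ab)^\theta B^{1+\theta}$ is a concave function of $B$ with derivative in $[\frac12,1]$. Let $\Lambda$ be the supremum of
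$$\big(\delta^2w+(\delta w)^2-|\eta|^2/|\xi|^2\big)/\tilde B$$
over all configurations with $\xi\neq0$. It is enough to prove
\begin{equation}\label{goal}
\Lambda\leq CK+C_\kappa H.
\end{equation}
We may therefore assume that $\Lambda$ exceeds $K$ and any given constant $C_\kappa$.

The quotient is invariant under scaling of the nodes, so we take a maximizing sequence with $|\xi|=1$. As $w$ is Lipschitz, $|\delta w|\leq C$ and $|\delta^2w|\leq C(1/r+|\eta|)$. Hence $|\eta|^2\leq C/r$ along the sequence. Differentiating along the interpolating parabola we now get $|q|\leq C(1+|\eta|)$. The same bound holds for $\delta^2w$, with a constant depending on $w$. So $\eta$ stays bounded and $\Lambda<\infty$, and the Lipschitz bound gives $r\leq C_\kappa/\Lambda$. We obtain a limit configuration with
$$|\xi|=1,\qquad r|\eta|^2\leq C,\qquad r\leq C_\kappa/\Lambda,$$
at which the function
$$T=\delta^2w+(\delta w)^2-|\eta|^2/|\xi|^2-\Lambda\tilde B$$
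attains its maximum $0$. Errors of size $C_\kappa r$ will be absorbed in $O(1)$.

Suppose that one of the points lies on $\po$. Then $\bar p^2\leq2p^2+Cr$ and $\psi(x_0)\leq Cr\leq\varepsilon$, so $B\geq c_\kappa+p^2/2$. Lemma \ref{limit} i) and $T=0$ give $\Lambda B\leq C+CK(p^2+r)$. Since $Kr\leq C_\kappa$, this proves \eqref{goal}.

Otherwise $ab>0$ by Lemma \ref{limit} ii). The components of $x_\pm-x_0$ normal to $M$ at $x_0$ are $O(t_\pm^2)$, so the normal component of $\eta$ is $O(1)$. The derivative of $T$ in $x_0$ vanishes, so the tangential component of $2\eta$ is $\nabla w+O_\kappa(\Lambda ab)=O(1)$. Thus the configuration is regular.

\smallskip
\emph{Step 2: a lift for which $B$ is a supersolution.} Put
$$B_w=e^VV'-m'(w)p^2\geq c_\kappa,\qquad\Gamma(\zeta)=e^V\langle\xi,\zeta\rangle+\mu p\,\zeta\psi,$$
and regard $\Gamma$ as the column $(\Gamma(\zeta_j))$ at $x_0$. We claim that there is a lift $G=I+tP$ with $|P|\leq C_\kappa$ such that
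\begin{equation}\label{super}
A[B]\leq B_w\big(Aw+\tfrac12\epsilon_0\omega\big)+C_\kappa\Gamma\Gamma^*.
\end{equation}
To check this, we evaluate all forms on a unit vector $\zeta\in T^{1,0}_{x_0}M$.

Suppose first that $w(x_0)\geq\kappa$. Take $P=-V'\partial w\,e$, and put $\ell=-V'\zeta w$. By \eqref{lift},
$$\zeta[\xi]=\tfrac12\ell(\dot x-iJ\dot x)(0)+O(1),\qquad A[\xi]=O(1+|\ell|).$$
As $\dot x(0)=\xi+O(r)$, it follows that $\zeta[|\xi|^2]=\ell+O(1)$ and $A[|\xi|^2]=|\ell|^2+O(1+|\ell|)$. In the product rule the terms $|\ell|^2$ cancel, and we get
$$e^{-V}A[e^V|\xi|^2]\leq V'Aw+V''|\zeta w|^2+C(1+V'|\zeta w|)\leq V'(Aw+C/\lambda).$$
The last step uses $V_1'\geq0$, $V_1''\leq-(V_1')^2$, $V_0''=-\lambda V_0'$ and $V_0'\geq\lambda$. Here $C$ is independent of $\lambda,\gamma,\kappa,\varepsilon$. We fix $\lambda$ so that $C/\lambda\leq\frac14\epsilon_0\omega$ on unit vectors.

In the present case $|P|\leq C/\kappa$ and $e^VV'\geq c\kappa$. Moreover $m,m',m''$ tend to $0$ uniformly on $[\kappa/C,\infty)$ as $\varepsilon\to0$. So $A[\mu p^2]\leq-m'(w)p^2Aw+o(1)$, and \eqref{super} holds once $\varepsilon$ is small in terms of $\gamma$ and $\kappa$.

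Suppose now that $w(x_0)<\kappa$, and use an adapted frame. Put
$$d=\psi(x_0)+\varepsilon\leq2\kappa,\qquad\beta=m(\psi)|p|/d,\qquad Y=1+|\Gamma(\zeta)|/\varepsilon.$$
At $x_0$ we have $m(w)\geq c\,m(\psi)$ and, for small $\kappa$,
$$e^V\leq Cd,\qquad c\leq(e^V)'\leq C,\qquad(e^V)''\leq-c/\kappa.$$
Also $m'=-\gamma m^2/(t+\varepsilon)$ and $0\leq m''\leq3\gamma m^2/(t+\varepsilon)^2$. With the definition of $\Gamma$, with \eqref{lip} and with $\beta d\leq C$, this gives
\begin{equation}\label{beta}
B_w\geq c(1+\gamma d\beta^2),\qquad\beta(|\zeta\psi|+|\zeta w|)\leq CY.
\end{equation}
Let $P$ be the real scalar $-p\,m'(\psi)/(2\mu)$, so that $|P|\leq\gamma\beta$. By \eqref{lift},
$$\partial[p]=P\partial\psi,\qquad A[p]=2PA\psi+O(1),$$
$$\zeta[|\xi|^2]=O(1+|P|),\qquad A[|\xi|^2]=O(1+P^2).$$
In $A[\mu p^2]$ the coefficient of $A\psi$ is $2m'(\psi)p^2+4\mu pP=0$. This is why the Levi form does not matter. Dropping the term $-m''(w)p^2|\zeta w|^2\leq0$ and using \eqref{beta}, we are left with
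\begin{align*}
A[\mu p^2]+m'(w)p^2Aw&\leq C\mu|p|+2\big(\mu P^2+m''(\psi)p^2\big)|\zeta\psi|^2\\
&\quad+4|pP|\,|\zeta\mu|\,|\zeta\psi|\\
&\leq C(d\beta+\gamma Y^2).
\end{align*}
Similarly,
\begin{align*}
A[e^V|\xi|^2]-(e^V)'Aw&\leq-\frac c\kappa|\zeta w|^2+C|\zeta w|(1+\gamma\beta)+Cd(1+\gamma^2\beta^2)\\
&\leq C(\kappa+\gamma Y+\gamma^2d\beta^2).
\end{align*}
Since $d\beta\leq\gamma^2d\beta^2+d/\gamma^2$, the sum of these inequalities gives
$$A[B]\leq B_w\big(Aw+C(\gamma+\kappa/\gamma^2)\big)+C_\kappa|\Gamma(\zeta)|^2.$$
We fix $\gamma$ small and require $\kappa\leq\gamma^3$. This proves \eqref{super}.

\smallskip
\emph{Step 3: the term $(\delta w)^2$ absorbs $\Gamma$.} Let $\Lambda'=\Lambda\,\partial\tilde B/\partial B\in[\Lambda/2,\Lambda]$. The derivatives of $T$ in $x_\pm$ vanish and $\Lambda r\leq C_\kappa$. Hence
$$\zeta_jw(x_\pm)=2\langle\eta,\zeta_j(x_0)\rangle+t_\pm\big(2\Lambda'\Gamma(\zeta_j)+O_\kappa(1)\big).$$
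So for the lift of Step 2 we have $\partial[\delta w]=2\Lambda'\Gamma+O_\kappa(1)$. We apply Lemma \ref{three} i) with $k=2\delta w$, the concavity of $\tilde B$, \eqref{super} and \eqref{L}. They give
$$0\geq L[T]\geq(c_\kappa\Lambda-C_\kappa)\cF+(\Lambda^2-C_\kappa\Lambda)|\Gamma|_F^2-C_\kappa Hs^{\alpha-1}.$$
Consequently
\begin{equation}\label{trace}
\Lambda\cF\leq C_\kappa Hs^{\alpha-1}.
\end{equation}

\smallskip
\emph{Step 4: the tangent lift.} Now let $R=-A[T]\geq0$ be computed for the tangent lift. As $|Lw|\leq\cF$, we have $L[B]\leq C_\kappa\cF$. So Lemma \ref{three} i), \eqref{L} and \eqref{trace} give
\begin{equation}\label{upper}
D(R+\Lambda\omega)\leq\tr(FR)+\Lambda\cF\leq C_\kappa Hs^{\alpha-1}.
\end{equation}

To estimate $\cE T$ we use the identities
$$\partial_\pm\delta w=\delta^2w+t_\pm\partial_\pm\delta^2w,\qquad r\,\partial_+\partial_-\delta w=(\partial_+-\partial_-)\delta w.$$
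From $T=0$ and $\partial_\pm T=0$ we get $(1+2t_\pm\delta w)\,\partial_\pm\delta w=O_\kappa(\Lambda)$. Hence
$$|\cE(\delta w)^2|\leq C_\kappa(\Lambda/s+\Lambda^2)\leq C_\kappa\Lambda/s.$$
The first and the mixed second derivatives of $B$ and $|\eta|^2/|\xi|^2$ in the nodes are $O_\kappa(1)$, since they contain no second derivatives of $w$. As $s\leq C_\kappa/\Lambda$ is small, Lemma \ref{three} ii) and iii) give
$$eRe^*\geq\Lambda(c_\kappa s^{2\theta-2}-C_\kappa/s)\geq c_\kappa\Lambda s^{2\theta-2}.$$
By \eqref{det} and \eqref{upper},
$$c_\kappa\Lambda^ns^{2\theta-2}\leq H^ns^{n(\alpha-1)}=H^ns^{12\theta-2}.$$
Thus $\Lambda\leq C_\kappa H$, and \eqref{goal} is proved. To get \eqref{hess}, let $a=b\to0$ along a geodesic.
\end{proof}

Next we bound the tangential second derivatives of $v$ from above. The bound is best in complex tangential directions.

\begin{lm}\label{semi}
Let $\sigma>0$ be small. There is $\Lambda_0=C\sigma K+C_\sigma H^2$ with the following property. In boundary coordinates let $X$ be a unit vector tangent to $\po$ at $z=(x',0)$, and let $\tau=|(JX)\psi(z)|$. Then for all $\Lambda\geq\Lambda_0$ and $0<d\leq\sigma$,
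$$\frac{\partial^2}{\partial t^2}v(x'+tX,d)\Big|_{t=0}\leq C\Lambda+\frac{C\tau^{2+2\theta}}{\Lambda^\theta d}.$$
\end{lm}

\begin{proof}
\emph{Step 1: the test function.} Consider the curve $z(t)=(x'+tX+t^2X',0)$. We choose $X'$ to be a bounded multiple of $J\nu(z)$, in such a way that $(J\dot z)\psi$ has derivative zero at $t=0$. For a configuration put
$$\rho^2=|x_0-z|^2+|\xi-\dot z(0)|^2+|\eta-\tfrac12\ddot z(0)|^2+r^2,$$
$$Q=\sqrt{p^2+\rho^4},\qquad Y=\psi(x_0)+\rho^2+\tau^2/\Lambda.$$
On the set $\{Q\leq\sigma\}$ consider
$$T=\delta^2w-v(z)q-\Lambda\big(w(x_0)+c_2Q-(ab)^\theta Y^{1+\theta}\big),$$
where $c_2$ is a small constant under control, fixed before $\sigma$. We claim that
\begin{equation}\label{claim}
T\leq C\tau^{2+2\theta}\Lambda^{-\theta}.
\end{equation}

This implies the lemma. Indeed, take the three points on the curve $(x'+tX+t^2X',d)$ and let $a=b\to0$. Then $p=q=0$, and in the limit $\rho\leq Cd$. Also $2\delta^2w/d$ tends to the derivative in the statement, up to the bounded term $2X'v$.

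For $t\in[t_-,t_+]$ the $2$-jet of the curve $x$ at $t$ differs by $O(\rho)$ from the $2$-jet of the curve $z$ at $0$. By the choice of $z(t)$ it follows that, on this interval,
\begin{equation}\label{flat}
(\psi\circ x)',\ (\psi\circ x)'',\ \frac d{dt}\big((J\dot x)\psi\big)=O(\rho),\qquad|(J\dot x)\psi|\leq\tau+C\rho.
\end{equation}
In particular $|q|\leq C\rho$ and $\bar p\leq CQ$. Since $ab\leq\sigma$, for small $\sigma$ we have
\begin{equation}\label{side}
T\leq\delta^2w-v(z)q-\tfrac12c_2\Lambda Q+C\tau^{2+2\theta}\Lambda^{-\theta}.
\end{equation}

The supremum of $T$ is attained at a limit configuration. If $Q=\sigma$ there, Lemma \ref{weak} with $\kappa=\sigma^2$ gives
$$\delta^2w-v(z)q\leq(C\sigma K+C_\sigma H)Q.$$
If one of the points lies on $\po$, then \eqref{lip} and Lemma \ref{limit} i) give $|v(x_k)-v(z)|\leq C\rho(1+KQ)$, and therefore
$$\delta^2w-v(z)q\leq C(1+\sigma K)Q.$$
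In both cases \eqref{side} proves \eqref{claim}. By Lemma \ref{limit} ii), it remains to exclude a local maximum at a regular configuration.

\smallskip
\emph{Step 2: there is no such maximum.} Use an adapted frame and the tangent lift. As $\partial\psi$ is constant, \eqref{lift} and \eqref{flat} give
$$\partial[p]=e^*\,\delta\big(e(t)\partial\psi\big)/ee^*=O(\rho).$$
Also $\partial[\rho^2]=O(\rho)$ and $\rho^2\leq Q$, so $A[Q]=O(1)$. Furthermore $A[q]$ and $A[Y]$ are $O(1)$, and $\partial[Y]=\partial\psi+O(\rho)$. Put
$$R=-A[T]\geq0,\qquad R'=\Lambda\big(\omega+s^{2\theta}Y^{\theta-1}\partial[Y]\partial[Y]^*\big).$$
By Lemma \ref{three} i) and \eqref{L},
\begin{align*}
\tr(FR)\leq{}&C(\cF+Hs^{\alpha-1})-\Lambda(\epsilon_0-Cc_2-C\sigma^\theta)\cF\\
&-\theta\Lambda s^{2\theta}Y^{\theta-1}|\partial[Y]|_F^2.
\end{align*}
For small $c_2,\sigma$ and large $\Lambda$ this gives
\begin{equation}\label{up2}
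D(R+R')^n\leq CH^ns^{n(\alpha-1)}=CH^ns^{12\theta-2}.
\end{equation}

Now put $k=\sqrt Y/s\geq1$. We have $|\partial[Y]|\geq c$ and, by \eqref{flat}, $|e\,\partial[Y]|^2\leq C(\tau+\rho)^2\leq C\Lambda Y$. Therefore
$$D(R')^n\geq c\Lambda^ns^{4\theta-2}k^{-2},\qquad eR'e^*\leq C\Lambda^2.$$
By \eqref{flat} and \eqref{lip}, the first derivatives of $w(x_0)$, $p$, $Q$ and $Y^{1+\theta}$ in the nodes are $O(\rho)$. Their mixed second derivatives are $O(1)$. So Lemma \ref{three} ii) and iii) give
$$eRe^*\geq\Lambda\big(cs^{2\theta-2}Y^{1+\theta}-C\rho/s\big)\geq\Lambda(cs^{4\theta}k^2-Ck).$$
Fix a large $C_1$. If $k\leq C_1s^{-4\theta}$, then already $D(R')^n\geq c\Lambda^ns^{12\theta-2}$. Otherwise $eRe^*\geq c\Lambda s^{4\theta}k^2$, and \eqref{det} gives $D(R+R')^n\geq c\Lambda^{n-1}s^{8\theta-2}$. In either case \eqref{up2} yields $\Lambda^{n-1}\leq CH^n$, so $\Lambda\leq CH^2$. This contradicts the choice of $\Lambda_0$.
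\end{proof}

\begin{lm}\label{K}
We have $K\leq CH^2$.
\end{lm}

\begin{proof}
Take boundary coordinates $x=(x',d)$ centered at an arbitrary point of $\po$. Let $y$ be the linear function $y(x)=d\psi_0(J_0x)$, which depends only on $x'$. Put $\vartheta=\theta/3$, and let $\sigma$ be small.

\smallskip
\emph{Step 1: an upper bound for $v$ on $\po$.} Let $0<|x'|\leq\sigma$ and $Z=|y(x')|+|x'|^2$. Along the segment from $0$ to $x'$, the direction of $x'$ has $\tau\leq CZ/|x'|$. We apply Lemma \ref{semi} there with
$$d=Z^{1+\vartheta},\qquad\Lambda=\Lambda_0+d/|x'|^2.$$
Put $g(t)=v(tx',0)$. Since $|v(\cdot,d)-v(\cdot,0)|\leq CKd$, we obtain
\begin{align*}
g(1)-2g(\tfrac12)+g(0)&\leq C\Lambda_0|x'|^2+CKd+CZ^{2+2\theta}d^{-1-\theta}\\
&\leq C\Lambda_0|x'|^2+CKZ^{1+\vartheta},
\end{align*}
because $(1+\theta)(1-\vartheta)\geq1+\vartheta$. Apply this to $2^{-j}x'$, multiply by $2^j$ and sum over $j\geq0$. The left hand sides telescope to $g(1)-g(0)-g'(0)$. Thus, with $l(x)=v(0)+\nabla_{x'}v(0)\cdot x'$,
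\begin{equation}\label{bd}
\nu w=v\leq l+C\Lambda_0|x'|^2+CKZ^{1+\vartheta}\qquad\mbox{on }\po\cap\{|x|\leq\sigma\}.
\end{equation}

\smallskip
\emph{Step 2: a barrier.} In the half ball $\{|x|<\sigma,\ d>0\}$ put
$$P_1=d+|x|^2,\qquad P_2=\sqrt{P_1^2+y^2}.$$
At the origin $\partial y=i\partial\psi$. So for unit $\zeta\in T^{1,0}M$ we have $|\zeta y|\leq|\zeta P_1|+C|x|$. As $|x|^2\leq P_1\leq P_2\leq C\sigma$, evaluation on $\zeta$ gives
\begin{align*}
A(P_2^{1+\vartheta})&\leq C\sigma^\vartheta+CP_1^{\vartheta-1}|\zeta P_1|^2,\\
A(P_1^{1+\vartheta})&\geq-C\sigma^\vartheta+\vartheta P_1^{\vartheta-1}|\zeta P_1|^2.
\end{align*}
Hence for a large $C_1$ the function $\Pi=P_2^{1+\vartheta}-C_1P_1^{1+\vartheta}$ satisfies
$$L\Pi\leq C\sigma^\vartheta\cF,\qquad\Pi\geq cZ^{1+\vartheta}-C\sigma^\vartheta(w+|x|^2),\qquad\Pi(0,d)\leq0.$$
Consider
$$W=\nu w+S-l-C_2K\Pi-\Lambda_1(|x|^2+C_2w),\qquad\Lambda_1=C\sigma^\vartheta K+C_\sigma H^2.$$
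We choose first $C_2$ and then the constants in $\Lambda_1$ large. Then $LW\geq0$ by Lemma \ref{tang} and \eqref{L}. On $\{d=0\}$ we have $S=0$, so $W\leq0$ by \eqref{bd}. On $\{|x|=\sigma\}$ we have $W\leq0$ because $\nu w+S-l\leq C$. So $W\leq0$ in the half ball, and on its axis
$$w_d(0,d)\leq w_d(0,0)+C\Lambda_1d\qquad(0\leq d\leq\sigma).$$

\smallskip
\emph{Step 3: conclusion.} Since $U\geq0$, we have $\nabla^2w(\nu,\nu)+\nabla^2w(J\nu,J\nu)\geq-C$. As $(J\nu)\psi=0$, inequality \eqref{hess} with $\kappa=\sigma$ gives $w_{dd}\geq-C\Lambda_1$. Hence $|w_d(0,d)-w_d(0,0)|\leq C\Lambda_1d$. It follows that on the axis
$$|v_d|=|d\,w_d-w|/d^2\leq C\Lambda_1.$$
The center was arbitrary, $|\nabla_{x'}v|\leq C$, and $|\nabla v|\leq C_\sigma$ where $\psi\geq\sigma$. Therefore
$$K\leq C\sigma^\vartheta K+C_\sigma H^2.$$
It remains to fix $\sigma$ with $C\sigma^\vartheta\leq\frac12$.
\end{proof}

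By \eqref{hess} and Lemma \ref{K}, the Hessian of $w$ is bounded above by $CH^2$. The lower bound follows from $\nabla^2w(X,X)+\nabla^2w(JX,JX)\geq-C$. This proves Proposition \ref{apriori}.

\subsection{proof of Theorem \ref{main}}\label{ex}

Uniqueness follows from Proposition \ref{stab}.

Suppose first that the data are smooth and $h>0$. Let $\tr(\omega^{-1}A\phi)=1$, $\phi|_\po=0$. For small $t>0$ the function $-t\phi$ solves \eqref{NP} with a right hand side $h_0$ such that $0<h_0<1$ on $\bar\Omega$. We use the continuity method along the segment from $h_0$ to $h$. Openness holds because $L$ is elliptic and has no term of order zero. By Proposition \ref{apriori} the solutions are bounded in $\cC^2(\bar\Omega)$, so the equation is uniformly elliptic on them. For smooth equations which are uniformly elliptic and concave in the second derivatives, a $\cC^2(\bar\Omega)$ bound implies a $\cC^{2,\beta}(\bar\Omega)$ bound for some $\beta>0$ (see \cite{ckns} and \cite[Section 17.8]{gt}). Schauder estimates then give closedness, and we obtain a smooth solution.

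In general, extend $\psi,\omega,h$ to a neighborhood of $\bar\Omega$ and regularize them, adding a small constant to $h$. We get smooth $\psi_k,\omega_k,h_k$ which converge uniformly and are bounded in $\cC^4$, $\cC^2$, $\cC^{1,\alpha}$ respectively, with $0<h_k\leq1-\epsilon_0/2$ on $\{\psi_k\geq0\}$. The corresponding solutions satisfy $0\leq w_k\leq C\psi_k$ and $\|w_k\|_{\cC^2}\leq CH^2$. A subsequence converges in $\cC^1_{\rm loc}(\Omega)$ to a function $w$ which vanishes on $\po$ and satisfies
\begin{equation}\label{final}
\|w\|_\infty\leq C,\qquad\|w\|_{\cC^{1,1}(\bar\Omega)}\leq CH^2.
\end{equation}
Let $w$ be twice differentiable at $z$, with Taylor polynomial $w_z$ of degree two. For $t>0$ the functions $w_z\pm t|x-z|^2$, shifted by constants, touch $w_k$ from above and from below at points tending to $z$. Letting $k\to\infty$ and then $t\to0$, we see that \eqref{NP} holds at $z$. So it holds almost everywhere. \qed

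\section{the critical exponent}

We use the following elementary fact. Let $d\geq0$ be a Lipschitz function and let $0<\gamma\leq2$. Suppose that $\phi$ vanishes on $\{d=0\}$, is locally $\cC^{1,1}$ on $\{d>0\}$, and satisfies there
\begin{equation}\label{hold}
|\nabla^k\phi|\leq Cd^{\gamma-k}\qquad(k=0,1,2).
\end{equation}
Then $\phi\in\cC^\gamma$ locally. To see this, treat separately the pairs of points with $|x-y|\leq c\,d(x)$ and the remaining pairs.

For example, if $g\geq0$ is $\cC^{1,1}$ near $\bar\Omega$, then $|\nabla g|^2\leq Cg$. So for $p\leq n$, \eqref{hold} holds with $\phi=g^{p/n}$, $d=\sqrt g$ and $\gamma=2p/n$. For $p\geq n$ the function $g^{p/n}$ is $\cC^{1,1}$. This justifies the remark on $f=g^p$ in the introduction.

\begin{proof}[Proof of Theorem \ref{crit}]
i) The example is modelled on those in \cite{w,p2}. Write $z=(z',z_n)$. For a positive integer $l$ and $0<s<1$ put
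$$m=1+nl,\qquad Q=|z_n|^2+|z'|^{2m},\qquad u=Q^s.$$
The function $u$ is plurisubharmonic because $\log Q$ is. It is smooth off the origin, and it is not $\cC^{1,1}$ since $u(0,z_n)=|z_n|^{2s}$. We have $\det(Q_{j\bar k})=m^n|z'|^{2(m-1)(n-1)}$ and, for $z'\neq0$, $Q^{j\bar k}Q_jQ_{\bar k}=Q$. Hence $\det(u_{j\bar k})=s^{n+1}Q^{n(s-1)}\det(Q_{j\bar k})$. The Monge-Amp\`ere measure of a bounded function has no atoms, so $(\ddb u)^n=f\,dV$ with
$$f^{1/n}=c\,Q^{s-1}|z'|^{2l(n-1)}.$$
This function is smooth off the origin. Under $(z',z_n)\mapsto(tz',t^mz_n)$ it is homogeneous of degree $m\gamma$, where
$$\gamma=2s-2+\frac{2l(n-1)}{1+nl}.$$
Each derivative lowers the degree by at most $m$, so \eqref{hold} holds on bounded sets with $d=\sqrt Q$. Finally $\gamma\to2-\frac2n$ as $s\to1$ and $l\to\infty$, and by \cite{bt} $u$ is the only continuous solution with its boundary values.

ii) Let $\alpha_0=1-\frac2n<\alpha<1$. Regularize $h$ at scale $2^{-j}$ and add $C2^{-j}$. For large $j$ we get functions $0\leq h_j\leq1-\epsilon_0/2$ with
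$$\|h_j-h\|_\infty\leq C2^{-j},\qquad\|h_j\|_{\cC^1}\leq C,\qquad\|h_j\|_{\cC^{1,\alpha}}\leq C2^{j(\alpha-\alpha_0)}.$$
Let $w_j$ be the corresponding solutions of \eqref{NP}. Proposition \ref{stab}, \eqref{final} and interpolation give
$$\|w_{j+1}-w_j\|_{\cC^{1,\beta}}\leq C\,2^{-j(1-\beta)/2}\,4^{j(\alpha-\alpha_0)}.$$
Given $\beta<1$, this is summable for $\alpha$ close to $\alpha_0$. So $w_j$ converges in every $\cC^{1,\beta}(\bar\Omega)$. Its limit is a locally uniform limit of classical solutions of equations with uniformly convergent data, and is therefore a viscosity solution.
\end{proof}

\section{maximal plurisubharmonic functions}

Recall that a plurisubharmonic function is maximal if it dominates every plurisubharmonic function which it dominates outside a compact set. In a strictly pseudoconvex domain each continuous boundary function has a unique continuous maximal extension \cite{hl,p1}. This extension is Lipschitz for $\cC^{1,1}$ data \cite{p1}.

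\begin{prp}
If $\Omega$ is strictly pseudoconvex of class $\cC^{3,1}$ and $\varphi\in\cC^{3,1}(\bar\Omega)$, then the maximal extension of $\varphi|_\po$ belongs to $\cC^{1,1}(\bar\Omega)$.
\end{prp}

\begin{proof}
Let $u$ be given by Theorem \ref{main} with $\chi=0$ and $f=0$. Since $\ddb u\geq0$, it is plurisubharmonic \cite{hl}. By the approximation in Subsection \ref{ex}, no smooth strictly plurisubharmonic function touches $u$ from below. In a strictly pseudoconvex domain a continuous plurisubharmonic function with this property is maximal \cite[Section 4]{p1}.
\end{proof}

The assumption on $\varphi$ cannot be weakened on the H\"older scale, here or in Theorem \ref{main}. For $\frac32<s<2$ the function $(1-\re z_1)^s$ is maximal in the unit ball and is not $\cC^{1,1}$ up to the boundary. Its boundary values $2^{-s}|z-(1,0,\dots,0)|^{2s}$ are of class $\cC^{3,2s-3}$.

\end{document}
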